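# Elliptic Measure for Layered and Divergence-Free Coefficients

Claude

*Autonomous unpublished manuscript*

## Abstract

This paper concerns real divergence-form equations in $\mathbb R^{n+1}$, $n\ge 2$, whose coefficients are arbitrary measurable functions of a single coordinate.

We show that the Dirichlet problem with data in $L^p$, for $p$ large, is solvable in every Lipschitz or chord-arc domain, whatever its position relative to the layers. Such a result was previously available only in the plane.

We obtain the same conclusion for every elliptic matrix with divergence-free rows, and for products of such matrices with Dahlberg–Kenig–Pipher matrices.

We also prove converses. For a symmetric layered matrix, bounded solutions satisfy Carleson measure estimates exactly when the boundary is uniformly rectifiable.

## 1. Introduction

Fix $n\ge2$ and write points of $\mathbb R^{n+1}$ as $X=(x,t)$. Coefficient matrices are real and measurable, need not be symmetric, and satisfy
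$$\lambda|\xi|^2\le \xi\cdot A(X)\xi,\qquad |A(X)\xi|\le\Lambda|\xi|. \tag{1.1}$$
We call $A$ *layered* if $A(x,t)=A(t)$.

Let $\Omega$ be open and put $\delta(X)=\operatorname{dist}(X,\partial\Omega)$. We say that $(CM)^A$ holds in $\Omega$ if every bounded weak solution of $\operatorname{div}A\nabla u=0$ satisfies
$$\int_{\Omega\cap B(y,r)}|\nabla u|^2\,\delta\,dX\le Cr^n\|u\|_{L^\infty}^2\qquad(y\in\partial\Omega,\ r>0).$$
We say that $(D)^A_p$ holds if the solution with boundary data $f\in C_c(\partial\Omega)$ satisfies
$$\|Nu\|_{L^p(\partial\Omega)}\le C\|f\|_{L^p(\partial\Omega)},$$
where $N$ is the nontangential maximal operator. In a one-sided chord-arc domain, $(CM)^A$ is equivalent to $(D)^A_p$ for some $p<\infty$, and to the $A_\infty$ property of the elliptic measure $\omega_A$.

The planar theory begins with a result of Kenig, Koch, Pipher and Toro.

**Theorem 1.1** ([KKPT]). *If a real elliptic $2\times2$ matrix depends on only one coordinate, then in every bounded planar Lipschitz domain $(D)^A_p$ holds for some $p<\infty$.*

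Barton [B] extended this to coefficients with small imaginary part, again with no restriction on the position of the domain. The known extension to higher dimensions has a preferred direction.

**Theorem 1.2** ([HKMP]). *If $A$ is invariant under translations in some direction, and $\Omega$ lies above a Lipschitz graph in that direction, then $(D)^A_p$ holds for some $p<\infty$.*

For general domains one has the following result, which requires regularity of the coefficients.

**Theorem 1.3** ([KP], [DJ], [HMMTZ]). *Let $\Omega$ be a one-sided chord-arc domain and let $A$ satisfy the Dahlberg–Kenig–Pipher (DKP) condition. Then $\omega_A\in A_\infty$ if and only if $\Omega$ is chord-arc.*

Without connectivity, $(CM)^A$ characterizes uniform rectifiability for the Laplacian [HMM1, GMT] and for a subclass of DKP operators [AGMT, CHM]. For general measurable coefficients, both directions of Theorem 1.3 fail [CFK, DM].

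For layered $A$, Theorem 1.2 applies only to graphs in a direction parallel to the layers. It says nothing about $\{t>\phi(x)\}$, even for $\phi\in C^1$. Theorem 1.3 does not apply either. To our knowledge, two questions have remained open. Does Theorem 1.1 hold in higher dimensions? Does the link with uniform rectifiability survive for coefficients this rough? We answer both.

**Theorem 1.4.** *Let $\Omega\subset\mathbb R^{n+1}$ be open with uniformly rectifiable boundary.*

*(a) If $A$ is layered, then $(CM)^A$ holds in $\Omega$. The constant depends only on $n,\lambda,\Lambda$ and the uniform rectifiability constants.*

*(b) If $\Omega$ is bounded, then $(CM)^A$ holds for every $A$ on $\mathbb R^{n+1}$ that is measurable in $t$ and satisfies $|A(x,t)-A(x',t)|\le C|x-x'|^\alpha$ for some $\alpha>0$.*

*In either case, if $\Omega$ is chord-arc (for instance Lipschitz), then $\omega_A\in A_\infty$ and $(D)^A_p$ holds for some $p<\infty$.*

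Here is the converse.

**Theorem 1.5.** *Let $A$ be layered, and let $\Omega$ satisfy the corkscrew condition and have Ahlfors regular boundary. Suppose that $A$ is symmetric, or that $\Omega$ satisfies the Harnack chain condition. Then $\partial\Omega$ is uniformly rectifiable if and only if $(CM)^A$ and $(CM)^{A^T}$ hold.*

*In particular, a one-sided chord-arc domain is chord-arc if and only if $\omega_A,\omega_{A^T}\in A_\infty$.*

Theorem 1.4 comes from a more general statement.

**Theorem 1.6.** *Let $\Omega$ be open with uniformly rectifiable boundary. Suppose that $A$ satisfies (1.1) in $\Omega$ and that*
$$A=HM,$$
*where $H$ is an $(n+1)\times K$ matrix of DKP functions and $M$ is a bounded $K\times(n+1)$ matrix whose rows are divergence-free in $\Omega$. Then $(CM)^A$ holds. If $\Omega$ is chord-arc, then $\omega_A\in A_\infty$.*

The case $M=I$ is the theorem of Kenig and Pipher. The case $H=I$ assumes no regularity at all. It includes the linearized Monge–Ampère operator $A=\operatorname{cof}D^2\varphi$ for any uniformly convex $\varphi\in C^{1,1}$.

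The starting point is the idea behind [B, §§6.4 and 6.6]. There, dependence on one variable is used to write down Lipschitz solutions explicitly, and their boundary derivatives serve as test functions in a $Tb$ theorem. These test functions are rough, but their averages are invertible. We retain one property of the explicit solutions: their fluxes are bounded and divergence-free. We show that the averaged flux across the boundary is accretive at most scales, and use its reciprocal as a weight in an integration by parts. No conjugate functions are needed, so the argument works in every dimension.

Several other ingredients are borrowed. The change of variables in Section 4 extends one in [KKPT]. Dividing by the normal coefficient is the device of [KP]; see also [FP] for scalar DKP multipliers. The potential $\Psi$ in Section 5 is a version of the flux corrector from homogenization, a theory applied to elliptic measure in [KS, DGQM]. The converse follows the scheme of [HLMN] and [HMT].

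Theorem 1.5 is proven in Section 7, and Section 8 discusses sharpness. We now reduce the other two theorems to the results of Sections 3–6.

*Proof of Theorems 1.6 and 1.4.* Let $A=HM$, let $u$ be a solution with $|u|\le1$, and extend $u$ by zero to $\mathbb R^{n+1}\setminus\partial\Omega$.

Theorem 5.1 is a square-function estimate in a box. Theorem 6.1 converts it into $(CM)^A$ in every bounded Lipschitz subdomain of $\Omega$. By Caccioppoli's inequality, Theorem 3.2 applies to $|\nabla u|$ and gives $(CM)^A$ in $\Omega$. The statement about $\omega_A$ follows from Theorem 3.1. This proves Theorem 1.6.

If $A$ is layered, Lemma 4.1 provides a bi-Lipschitz change of variables after which its rows are divergence-free. Such changes preserve uniform rectifiability and $(CM)$, so Theorem 1.4(a) follows. Part (b) is proven in Section 6.2. The last assertion again follows from Theorem 3.1. ∎

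## 2. Definitions

Let $e=(0,\dots,0,1)$ and let $\sigma$ be $n$-dimensional Hausdorff measure. Constants $C$ depend only on the constants in the hypotheses; further dependence is shown by subscripts.

A closed set $E$ is *Ahlfors regular* if $\sigma(E\cap B(y,r))\approx r^n$ for $y\in E$ and $0<r<\operatorname{diam}E$. It is *uniformly rectifiable* if, in addition, a fixed proportion of each $E\cap B(y,r)$ lies in the image of an $n$-ball of radius $r$ under a map with uniformly bounded Lipschitz constant.

The corkscrew and Harnack chain conditions have their usual meaning. A domain that satisfies both and has Ahlfors regular boundary is *one-sided chord-arc*. It is *chord-arc* if its exterior also has corkscrews. In Theorem 1.5, and whenever elliptic measure appears, we assume that $\Omega$ is bounded or $\partial\Omega$ is unbounded.

A bounded, locally Lipschitz function $h$ on $\Omega$ is a *DKP function* if
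$$|\nabla h|\le C/\delta,\qquad \int_{\Omega\cap B(y,r)}|\nabla h|^2\delta\le Cr^n\quad(y\in\partial\Omega,\ r>0).$$
Divergence is always understood in the sense of distributions.

An Ahlfors regular set has a system of dyadic cubes $Q$, with centers $x_Q\in Q$, $\operatorname{diam}Q\le\ell(Q)$ and $\sigma(Q)\approx\ell(Q)^n$. A family $\mathcal F$ of cubes *packs* if $\sum_{Q\in\mathcal F,\,Q\subset Q_1}\sigma(Q)\le C\sigma(Q_1)$ for every cube $Q_1$. A *tree* is a family $\mathbf S$ with a largest cube $R$, its *top*, such that $Q\in\mathbf S$ and $Q\subset Q'\subset R$ imply $Q'\in\mathbf S$.

A cube $Q$ of $E$ is *$(\varepsilon,K_0)$-flat* if there is a half-space $\Pi$ such that, with $B=B(x_Q,\varepsilon^{-2}\ell(Q))$,
$$\Pi\cap B\cap E=\emptyset,\qquad \operatorname{dist}(Q,\partial\Pi)\le K_0\ell(Q),\qquad \sup_{Z\in\partial\Pi\cap B}\operatorname{dist}(Z,E)\le\varepsilon\ell(Q).$$

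Fix an even function $\chi\in C_c^\infty(\mathbb R^n)$, supported in the unit ball, with integral one. Let $P_t$ and $R_t$ be convolution with $t^{-n}\chi(x/t)$ and with the vector kernel $t^{-n}(x/t)\chi(x/t)$, respectively. Differentiating the kernel gives
$$\partial_tP_tv=-\operatorname{div}_xR_tv. \tag{2.1}$$
Let $\nabla$ denote the gradient in $(x,t)$. The kernels of $R_t$, $t\nabla P_t$ and $t\nabla R_t$ have mean zero, so Plancherel's theorem gives
$$\int_{\mathbb R^{n+1}_+}\big(|R_tv|^2+|t\nabla P_tv|^2+|t\nabla R_tv|^2\big)\frac{dX}{t}\le C\|v\|_{L^2}^2. \tag{2.2}$$

For $\Psi$ with values in $\mathbb R^n$, write $\operatorname{curl}\Psi=(\partial_t\Psi,-\operatorname{div}_x\Psi)$.

## 3. Useful theorems

We will use the following published results.

**Theorem 3.1** ([CHMT]; [DJ], [AHMNT]). *In a one-sided chord-arc domain, the following are equivalent for any real elliptic $A$: $(CM)^A$; $\omega_A\in A_\infty$; $(D)^A_p$ for some $p<\infty$. Such a domain is chord-arc if and only if its boundary is uniformly rectifiable.*

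**Theorem 3.2** ([HMM2]). *Let $E$ be uniformly rectifiable and $\delta=\operatorname{dist}(\cdot,E)$. Let $F$ satisfy $\int_{B(X,\delta(X)/2)}|F|^2\le C\delta(X)^{n-1}$ for $X\notin E$. Suppose that in each bounded Lipschitz domain $D\subset\mathbb R^{n+1}\setminus E$, the measure $|F|^2\operatorname{dist}(\cdot,\partial D)\,dX$ is Carleson, with norm controlled by the Lipschitz character of $D$. Then $|F|^2\delta\,dX$ is a Carleson measure in $\mathbb R^{n+1}\setminus E$.*

**Theorem 3.3** ([CHM]; see also [GMT], [AGMT]). *Let $\Omega$ have corkscrews and Ahlfors regular boundary, and let $(CM)^A$ hold for a real elliptic $A$. Then the cubes of $\partial\Omega$ split into an exceptional family that packs and disjoint trees whose tops pack.*

*For each tree $\mathbf S$, with top $R$, there are $\kappa>0$ and $X_{\mathbf S}\in\Omega$ with $\delta(X_{\mathbf S})\ge\ell(R)/C$ such that, whenever $y\in Q\in\mathbf S$,*
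$$\omega_A^{X_{\mathbf S}}\big(B(y,\ell(Q)/C)\big)\le C\kappa\,\ell(Q)^n,\qquad \omega_A^{X_{\mathbf S}}\big(B(y,C\ell(Q))\big)\ge\kappa\,\ell(Q)^n.$$

**Theorem 3.4** ([HLMN]). *An Ahlfors regular set is uniformly rectifiable if there is a $K_0$ such that, for every small $\varepsilon>0$, the cubes that are not $(\varepsilon,K_0)$-flat pack.*

**Theorem 3.5** ([Do]). *Let $A$ and $f$ be bounded on $B(0,1)$ and $\alpha$-Hölder in $x$, uniformly in $t$. If $\operatorname{div}A\nabla z=\operatorname{div}f$, then*
$$\|z\|_{W^{1,\infty}(B(0,1/2))}\le C\big(\|z\|_{L^2}+\|f\|_{L^\infty}+[f]_{x,\alpha}\big),$$
*where $[f]_{x,\alpha}$ is the Hölder seminorm in $x$.*

We also use Caccioppoli's and Harnack's inequalities, and the Hölder continuity of solutions that vanish on an Ahlfors regular boundary.

Finally, in the setting of Theorem 3.3, the Green function $G=G_A(X_0,\cdot)$ solves the equation for $A^T$ away from $X_0$. Extend it by zero outside $\Omega$. For $y\in\partial\Omega$ and $r<\delta(X_0)/C$, we have the standard estimates (see [AGMT])
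$$\sup_{B(y,r)}G\le Cr^{1-n}\omega_A^{X_0}(B(y,4r)),\qquad \omega_A^{X_0}(B(y,r))\le Cr^{n-1}\sup_{B(y,4r)}G. \tag{3.1}$$

## 4. Explicit solutions

### 4.1. Solutions as coordinates

If $Y$ is bi-Lipschitz and $\operatorname{div}A\nabla u=0$, then $u\circ Y^{-1}$ solves the equation with the elliptic matrix
$$A_Y=\big(|\det DY|^{-1}\,DY\,A\,DY^T\big)\circ Y^{-1}.$$
This operation commutes with transposition. So if the components of $Y$ solve the equation for $A^T$, then the coordinate functions solve the equation for $A_Y^T$. This says exactly that the rows of $A_Y$ are divergence-free.

**Lemma 4.1.** *If $A$ is layered, there is a bi-Lipschitz map $Y$ of $\mathbb R^{n+1}$, with constant $C(n,\lambda,\Lambda)$, such that $A_Y$ is layered and $A_Ye=e$. The rows of $A_Y$ are divergence-free, and $DY$ depends only on $t$.*

*Proof.* Write $Ae=(b(t),d(t))$, so that $\lambda\le d\le\Lambda$. Put
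$$Y(x,t)=\Big(x-\int_0^t\frac{b}{d}\,ds,\ \int_0^t\frac{ds}{d}\Big).$$
This map is bi-Lipschitz and takes horizontal planes to horizontal planes, so $A_Y$ is layered. Since $\det DY=1/d$ and $DY^Te=e/d$, the last column of $A_Y$ is $DY(b,d)=e$.

The divergence of a row of a layered matrix is the $t$-derivative of its last entry, which here is constant. ∎

### 4.2. Interior estimates

The next lemma is classical [CKV], and is needed only for the converse.

**Lemma 4.2.** *Let $A$ be layered with $Ae=e$, and let $\operatorname{div}A^T\nabla u=0$ in $B(X,2r)$. Then each $\partial_{x_k}u$ solves the same equation, $|D^2u|\le C|\nabla\nabla_xu|$, and*
$$r|\nabla u|+r^2|D^2u|\le C\sup_{B(X,2r)}|u|\quad\text{on }B(X,r).$$
*The bound on $\nabla u$ holds for solutions of any layered equation.*

*Proof.* Take $r=1$. By difference quotients and Caccioppoli's inequality, every $\partial_x^\gamma u$ is a solution, with local $W^{1,2}$ bounds. The last row of $A^T$ is $e$, so the equation reads
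$$\partial_t^2u=-c(t)\cdot\nabla_x\partial_tu-a(t):D_x^2u$$
for some bounded $a$ and $c$. This gives the pointwise inequality, and local $L^2$ bounds for $\partial_t^2\partial_x^\gamma u$.

Sobolev embedding in $x$ and then in $t$ bounds $\partial_x^\gamma u$ and $\partial_t\partial_x^\gamma u$. The equation then bounds $\partial_t^2u$. For the last statement, change variables by applying Lemma 4.1 to the transposed matrix. ∎

## 5. Square-function estimates on the half-space

Let $\mathcal R=(-4,4)^n\times(0,4)$. Call $h$ *slow* if it is locally Lipschitz on $\mathcal R$ and
$$\|h\|_{L^\infty}^2+\int_{\mathcal R}|\nabla h|^2\,t\,dX\le C.$$
Sums, products and Lipschitz functions of slow functions are slow.

**Theorem 5.1.** *Suppose that $A$ satisfies (1.1) in $\mathcal R$ and*
$$A^Te=\sum_{k=1}^Kg_kV_k,$$
*where the $g_k$ are slow and the $V_k$ are bounded divergence-free vector fields. If $\operatorname{div}A\nabla u=0$ and $|u|\le1$ in $\mathcal R$, then*
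$$\int_{(-1,1)^n\times(0,1)}|\nabla u|^2\,t\,dX\le C.$$

The proof uses two lemmas, which are established in Sections 5.2 and 5.3.

**Lemma 5.2.** *Let $V$ be bounded and divergence-free in $\mathcal R$. There are a bounded function $v$, supported in $[-4,4]^n$, and a field $\Psi$ with $|\Psi|\le Ct$, such that in $\mathcal R$*
$$V=(R_tv,\,P_tv)+\operatorname{curl}\Psi.$$
*In particular, $\operatorname{curl}\Psi$ is bounded.*

Let $v_k$ and $\Psi_k$ correspond to $V_k$. Define the *averaged flux*
$$m=\sum_kg_k\,P_tv_k.$$
By (2.2), $m$ is slow.

**Lemma 5.3.** *The set $\mathcal N=\{m<\lambda/2\}\cap\big((-2,2)^n\times(0,2)\big)$ satisfies $\int_{\mathcal N}dX/t\le C$.*

### 5.1. Proof of Theorem 5.1

Fix a small $\epsilon>0$. Choose a smooth $0\le\zeta\le1$, supported in $(-2,2)^n\times(\epsilon,2)$ and equal to $1$ on $(-1,1)^n\times(2\epsilon,1)$, with
$$|\nabla\zeta|\le C+C\epsilon^{-1}\mathbf 1_{\{\epsilon\le t\le2\epsilon\}}.$$
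By Caccioppoli's inequality, the integral of $|\nabla u|$ over $(-2,2)^n\times(s/2,s)$ is at most $C$ for each $s\le2$. Hence
$$\int|\nabla\zeta|+\int t\,|\nabla u|\,|\nabla\zeta|\le C. \tag{5.1}$$

Let $S^2=\int|\nabla u|^2\,t\,\zeta^2$, which is finite. It suffices to show that $S^2\le C(1+S)$ with $C$ independent of $\epsilon$.

Put $w=u^2$ and $\theta=1/\max(m,\lambda/2)$. Then $\theta$ is slow and $\theta\approx1$. Testing the equation with $u\,t\,\theta\zeta^2$ gives
$$\int (A\nabla u\cdot\nabla u)\,t\,\theta\zeta^2=-\frac12\int(\theta A^Te)\cdot\nabla w\,\zeta^2-\int u\,t\,A\nabla u\cdot\nabla(\theta\zeta^2).$$
The left side is at least $S^2/C$. The last term is at most $C(1+S)$, by Cauchy–Schwarz and (5.1).

Call a bounded vector field $Z$ *harmless* if
$$\Big|\int Z\cdot\nabla w\,\zeta^2\Big|\le C(1+S).$$
We must show that $\theta A^Te$ is harmless. By Lemma 5.2,
$$\theta A^Te=e+(\theta m-1)e+\sum_k\theta g_k\,(R_tv_k,0)+\sum_k\theta g_k\operatorname{curl}\Psi_k. \tag{5.2}$$

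The field $e$ is harmless: integrate by parts in $t$ and use (5.1).

Since $|\nabla w|\le2|\nabla u|$, Cauchy–Schwarz shows that $Z$ is harmless whenever $\int_{\operatorname{supp}\zeta}|Z|^2/t\le C$. This covers the second term of (5.2) by Lemma 5.3, because $\theta m-1$ is bounded and vanishes where $m\ge\lambda/2$. It covers the third term by (2.2).

For the last term, let $h=\theta g_k$, $\Psi=\Psi_k$ and $\varphi=h\zeta^2$. We have
$$\int\operatorname{curl}\Psi\cdot\nabla w\,\varphi=\int\Psi\cdot\big(\partial_tw\,\nabla_x\varphi-\partial_t\varphi\,\nabla_xw\big). \tag{5.3}$$
For smooth $w$ this is an integration by parts, in which the mixed derivatives of $w$ cancel. It extends to $w\in W^{1,2}_{loc}$, since $\Psi$ and $\operatorname{curl}\Psi$ are bounded and $\varphi$ is Lipschitz with compact support.

As $|\Psi|\le Ct$ and $h$ is slow, (5.3) is bounded by
$$C\int t\,|\nabla u|\,\big(|\nabla h|\,\zeta^2+|\nabla\zeta|\big)\le C(1+S).$$
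Thus every term of (5.2) is harmless, and $S\le C$. Let $\epsilon\to0$. ∎

### 5.2. Decomposing a divergence-free field

*Proof of Lemma 5.2.* Write $V=(V',V'')$ with $V''=V\cdot e$, and let $\Psi^0(x,t)=\int_0^tV'(x,s)\,ds$. Then
$$\partial_t\big(V''+\operatorname{div}_x\Psi^0\big)=\operatorname{div}V=0,$$
so $V''+\operatorname{div}_x\Psi^0$ is a distribution $v$ in $x$ alone.

For $\eta\in C_c^\infty((-4,4)^n)$ and small $s>0$,
$$|\langle v,\eta\rangle|=\Big|\frac1s\int_0^s\!\!\int\big(V''\eta-\Psi^0\cdot\nabla\eta\big)\Big|\le\|V\|_{L^\infty}\big(\|\eta\|_{L^1}+s\|\nabla\eta\|_{L^1}\big).$$
Letting $s\to0$ gives $\|v\|_{L^\infty}\le\|V\|_{L^\infty}$. Extend $v$ by zero.

By (2.1), $v-P_tv=\operatorname{div}_x\int_0^tR_sv\,ds$. Set
$$\Psi=\Psi^0-\int_0^tR_sv\,ds.$$
Then $|\Psi|\le Ct$ and $\partial_t\Psi=V'-R_tv$. Also,
$$-\operatorname{div}_x\Psi=(V''-v)+(v-P_tv)=V''-P_tv.\qquad∎$$

### 5.3. The averaged flux is accretive at most scales

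*Proof of Lemma 5.3.* Ellipticity and the last component of Lemma 5.2 give
$$\lambda\le e\cdot A^Te=m-\sum_kg_k\operatorname{div}_x\Psi_k\quad\text{a.e.} \tag{5.4}$$

Let $N$ be a large power of two. Consider the wide boxes $W=I\times(s,2s)$, where $s\le1/N$ is dyadic and $I\subset[-2,2]^n$ is a dyadic cube of side $Ns$. Write $h_W$ for the mean of $h$ on $W$.

The function $\operatorname{div}_x\Psi_k$ is bounded, and $|\Psi_k|\le Cs$ on $W$. Integrating against Lipschitz approximations of $\mathbf 1_I$ therefore gives
$$|(\operatorname{div}_x\Psi_k)_W|\le C/N.$$
Average (5.4) over $W$, replacing each $g_k$ by its mean. This yields
$$m_W\ge\lambda-\frac CN-C\sum_k\big(|g_k-(g_k)_W|\big)_W.$$

Fix $N$ so that $C/N\le\lambda/4$. At every point of $\mathcal N\cap W$ we then have
$$\frac\lambda4\le|m-m_W|+C\sum_k\big(|g_k-(g_k)_W|\big)_W.$$
Square this, integrate, and apply Poincaré's inequality on $W$:
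$$\int_{\mathcal N\cap W}\frac{dX}{t}\le C_N\int_W\Big(|\nabla m|^2+\sum_k|\nabla g_k|^2\Big)\,t\,dX.$$

The boxes $W$ tile $(-2,2)^n\times(0,2/N)$, and $m$ and the $g_k$ are slow. So the sum over $W$ is bounded. The region $t\ge2/N$ contributes at most $C_N$. ∎

## 6. Buildup and patching

### 6.1. Lipschitz domains

**Theorem 6.1.** *Let $A=HM$ in $\Omega$, as in Theorem 1.6. Then $(CM)^A$ holds in every bounded Lipschitz domain $D\subset\Omega$. The constant depends on $D$ only through its Lipschitz character.*

*Proof.* First, the entries of $H$ are DKP functions in $D$. Indeed, $\delta_D\le\delta$ in $D$. Let $y\in\partial D$ and $r>0$. If $\delta(y)\le2r$, then $B(y,r)$ lies in a ball of radius $3r$ centered on $\partial\Omega$. Otherwise $|\nabla H|\le C/r$ on $B(y,r)$. In both cases,
$$\int_{D\cap B(y,r)}|\nabla H|^2\delta_D\le Cr^n.$$

The hypotheses are invariant under rotations, translations and dilations. So consider a boundary point and a scale below a small multiple of the localization radius of $D$. We may assume that the point is $0$ and that $D$ agrees with $\{t>\phi(x)\}$ in a large ball, where $\phi$ is Lipschitz and $\phi(0)=0$.

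Use the Dahlberg–Kenig–Stein map
$$\Phi(x,t)=\big(x,\ c_0t+P_t\phi(x)\big).$$
By (2.1), $|\partial_tP_t\phi|\le C\|\nabla\phi\|_{L^\infty}$. So for $c_0$ large, $\Phi$ maps $\mathbb R^{n+1}_+$ bi-Lipschitzly onto $\{t>\phi\}$, and $J=\det D\Phi\ge1$. We may assume that $\Phi(\mathcal R)\subset D$ and that $\delta_D\circ\Phi\approx t$ on $\mathcal R$.

Applying (2.2) to a truncation of $\nabla\phi$ shows that the entries of $D\Phi$ are slow. Hence so are those of $D\Phi^{-1}$, the inverse matrix. The entries of $H\circ\Phi$ are slow by the first paragraph.

The function $u\circ\Phi$ solves the equation with matrix
$$\tilde A=\big[D\Phi^{-1}(H\circ\Phi)\big]\,\big[J\,(M\circ\Phi)\,D\Phi^{-T}\big].$$
The first factor is slow. If $V$ is a row of $M$, the corresponding row of the second factor is $J\,D\Phi^{-1}(V\circ\Phi)$. This field is bounded, and it is divergence-free by a change of variables in the weak formulation.

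Thus $\tilde A^Te$ has the form required in Theorem 5.1. Changing variables back gives the Carleson estimate on $D\cap B(0,c)$.

This proves $(CM)^A$ for all small balls. For the remaining balls, cover $\partial D$ by boundedly many small ones and use Caccioppoli's inequality on the rest of $D$. ∎

### 6.2. Patching: layers that vary in $x$

*Proof of Theorem 1.4(b).* Fix $X_0=(x_0,t_0)\in\partial\Omega$ and a small $r>0$. Let $A_0(t)=A(x_0,t)$, and let $Y^0$ be the map given by Lemma 4.1 for $A_0$. Its components solve the equation for $A_0^T$.

For each $i$, solve
$$\operatorname{div}A^T\nabla z_i=\operatorname{div}f_i,\qquad f_i=(A_0-A)^T\nabla Y^0_i,\qquad z_i\in W^{1,2}_0(B(X_0,4r)).$$
Then $Y_i^0+z_i$ solves the equation for $A^T$ in this ball.

Since $\nabla Y^0$ depends only on $t$, we have $\|f_i\|_{L^\infty}+r^\alpha[f_i]_{x,\alpha}\le Cr^\alpha$. The energy estimate and Theorem 3.5, rescaled, give
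$$|z|/r+|\nabla z|\le Cr^\alpha\quad\text{on }B(X_0,2r).$$

Let $\eta$ be a cutoff supported in $B(X_0,2r)$ and equal to $1$ on $B=B(X_0,r)$, with $|\nabla\eta|\le C/r$. If $r$ is small, independently of $X_0$, then $Y=Y^0+\eta z$ is a bi-Lipschitz map of $\mathbb R^{n+1}$. By Section 4.1, $A_Y$ has divergence-free rows in $Y(B)$.

The set $E=\partial\Omega\cup\partial B$ is uniformly rectifiable, with constants depending also on $\operatorname{diam}(\Omega)/r$. Hence so is $Y(E)$. Moreover, $Y(\Omega\cap B)$ is a union of components of $\mathbb R^{n+1}\setminus Y(E)$.

On those components use the matrix $A_Y$ and the solution $u\circ Y^{-1}$. On the others use the identity matrix and the zero solution. Theorem 1.6 now applies in $\mathbb R^{n+1}\setminus Y(E)$.

On $B(X_0,r/2)$ we have $\operatorname{dist}(\cdot,E)=\delta$. This gives the Carleson estimate for balls centered at $X_0$ of radius at most $r/2$. Larger balls are handled by covering, as before. ∎

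## 7. Converses

In this section we prove Theorem 1.5. Since $A^T$ is also layered, one implication is Theorem 1.4(a). The final assertion then follows from the equivalence and Theorem 3.1.

So assume $(CM)^A$ and $(CM)^{A^T}$. The hypotheses and the conclusion are bi-Lipschitz invariant, and the map $A\mapsto A_Y$ preserves symmetry. By Lemma 4.1 we may therefore suppose that $Ae=e$.

Apply Theorem 3.3 to $A$ and to $A^T$, and intersect the two families of trees. A nonempty intersection of two trees is a tree whose top is one of the original tops. Hence the new tops still pack.

Fix a resulting tree $\mathbf S$ with top $R$. Let $u=G_A(X_{\mathbf S},\cdot)/\kappa$, and let $\tilde u$ be the analogous function for $A^T$. If $A$ is symmetric, take $\tilde u=u$. Away from the poles,
$$\operatorname{div}A^T\nabla u=0,\qquad\operatorname{div}A\nabla\tilde u=0\qquad\text{in }\Omega.$$

Apply (3.1) and Theorem 3.3 to a cube $Q\in\mathbf S$ and its ancestors. We obtain constants $C_0,C_1$ such that, for $f\in\{u,\tilde u\}$ and $\ell(Q)\le r\le\ell(R)/C_1$,
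$$\sup_{B(x_Q,r)}f\le C_0r,\qquad\sup_{B(x_Q,C_0\ell(Q))}f\ge\ell(Q)/C_0. \tag{7.1}$$
The poles lie outside $B(x_Q,\ell(R)/C_1)$.

For $N\ge2$, put
$$U_Q=\{X\in\Omega:\ |X-x_Q|\le N\ell(Q),\ \delta(X)\ge\ell(Q)/N\},\qquad \beta_N(Q)=\ell(Q)^{-n}\int_{U_Q}|D^2u|^2\,\tilde u .$$

**Lemma 7.1.** *If $Q_0\in\mathbf S$ and $\ell(Q_0)\le\ell(R)/C_N$, then*
$$\sum_{Q\in\mathbf S,\ Q\subset Q_0}\beta_N(Q)\,\ell(Q)^n\le C_N\,\ell(Q_0)^n.$$

**Lemma 7.2.** *For each $\varepsilon\in(0,1)$ there is an $N$, independent of $\mathbf S$, with the following property. If $Q\in\mathbf S$, $\ell(Q)\le\ell(R)/N$ and $\beta_N(Q)\le1/N$, then $Q$ is $(\varepsilon,C_0+1)$-flat.*

*Proof of Theorem 1.5.* Fix $\varepsilon$ and the corresponding $N$. A cube that is not flat is exceptional, or lies within boundedly many generations of the top of its tree, or has $\beta_N(Q)>1/N$.

The first two families pack. For the third, fix a cube $Q_1$. The part of a tree contained in $Q_1$, if nonempty, has a largest cube $R'$, which is either $Q_1$ or the top of the tree. By Lemma 7.1 and Chebyshev's inequality, this part contributes at most $C_N\sigma(R')$. Since the tops pack, the total is at most $C_N\sigma(Q_1)$.

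Theorem 3.4 now shows that $\partial\Omega$ is uniformly rectifiable. ∎

### 7.1. A square-function estimate for the Green function

*Proof of Lemma 7.1.* It suffices to bound the sum over a finite nonempty subfamily $\mathcal F$. The function
$$d(X)=\min_{Q\in\mathcal F}\big(\ell(Q)+|X-x_Q|\big)$$
is $1$-Lipschitz and bounded below by a positive constant.

Let $0\le\eta\le1$ be Lipschitz, with $\eta=1$ on $[0,1]$ and $\eta=0$ on $[2,\infty)$. On $\Omega$ define
$$\zeta(X)=\eta\Big(\frac{d(X)}{2N^2\delta(X)}\Big)\,\eta\Big(\frac{|X-x_{Q_0}|}{(N+1)\ell(Q_0)}\Big).$$
Then $\zeta$ is Lipschitz and compactly supported in $\Omega$, and $\zeta=1$ on $U_Q$ for every $Q\in\mathcal F$.

If $X\in\operatorname{supp}\zeta$, then some $Q\in\mathcal F$ has $\ell(Q)+|X-x_Q|\le4N^2\delta(X)$. We may apply (7.1) with $r=5N^2\delta(X)$, because $\ell(Q_0)\le\ell(R)/C_N$. This gives $u+\tilde u\le C_N\delta(X)$ on $B(X,\delta(X)/2)$. By Lemma 4.2,
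$$\tilde u/\delta+|\nabla u|+|\nabla\tilde u|+\delta|D^2u|\le C_N\quad\text{on }\operatorname{supp}\zeta. \tag{7.2}$$

Next we claim that
$$\int|\nabla\zeta|\le C_N\ell(Q_0)^n. \tag{7.3}$$
This is clear for the term in which the second factor is differentiated. The gradient of the first factor is at most $C/\delta$ and vanishes off
$$T=\{2N^2\delta\le d\le4N^2\delta\}.$$

For $X\in T\cap\operatorname{supp}\zeta$, the points $y\in\partial\Omega$ with $|y-X|\le2\delta(X)$ form a set of measure at least $\delta(X)^n/C$. Each such $y$ satisfies $d(y)\approx N^2\delta(X)$. By Fubini's theorem,
$$\int_{T\cap\operatorname{supp}\zeta}\frac{dX}{\delta}\le C\int_{\partial\Omega\cap B(x_{Q_0},C_N\ell(Q_0))}\ \int_{\substack{|X-y|\le2\delta(X)\\ \delta(X)\approx d(y)/N^2}}\frac{dX}{\delta^{n+1}}\,d\sigma(y).$$
The inner integral is bounded, which proves (7.3).

Let $w=|\nabla_xu|^2$ and $u_k=\partial_{x_k}u$. Test the equation for $u_k$ with $u_k\tilde u\zeta$, and the equation for $\tilde u$ with $w\zeta$. This gives
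$$2\sum_{k=1}^n\int(A^T\nabla u_k\cdot\nabla u_k)\,\tilde u\zeta=-\int A^T\nabla w\cdot\nabla(\tilde u\zeta)=\int\big(w\,A\nabla\tilde u-\tilde u\,A^T\nabla w\big)\cdot\nabla\zeta.$$

By Lemma 4.2, the left side is at least $C^{-1}\int|D^2u|^2\,\tilde u\zeta$. By (7.2) and (7.3), the right side is at most $C_N\ell(Q_0)^n$. Each point lies in at most $C_N$ of the sets $U_Q$, so the lemma follows. ∎

### 7.2. Nearly affine Green functions force flatness

*Proof of Lemma 7.2.* Suppose that the statement fails for every $N=j$, at a cube $Q_j$. Rescale so that $x_{Q_j}=0$ and $\ell(Q_j)=1$, dividing $u$ and $\tilde u$ by the old side length. Call the results $\Omega_j$, $u_j$ and $\tilde u_j$.

By (7.1) and Hölder continuity up to the boundary, a subsequence of the $u_j$ converges locally uniformly on $\mathbb R^{n+1}$ to a continuous function $u_\infty\ge0$. It satisfies $u_\infty(0)=0$, and $u_\infty(X_*)\ge1/C_0$ at some point with $|X_*|\le C_0$.

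Let $F$ be a compact subset of $\{u_\infty>0\}$. For large $j$, the function $u_j$ is positive on a fixed neighborhood of $F$. Hence $F\subset U_{Q_j}$.

We also have $\tilde u_j\ge c_F>0$ on $F$. In the symmetric case this holds because $\tilde u_j=u_j$. Otherwise, (7.1) and Hölder continuity give a point at distance comparable to $1$ from both $0$ and $\partial\Omega_j$ at which $\tilde u_j\ge1/(2C_0)$. Harnack chains of bounded length join this point to $F$, and the bound follows.

Since $\beta_j(Q_j)\to0$, we conclude that $D^2u_j\to0$ in $L^2(F)$. Thus $u_\infty$ equals an affine function $\ell$ on the component $O$ of $\{u_\infty>0\}$ containing $X_*$.

By continuity, $O$ is both open and relatively closed in $\{\ell>0\}$, so $O=\{\ell>0\}$. As $0\notin O$, this set is a half-space, and $\operatorname{dist}(0,\partial O)\le C_0$.

We claim that $\operatorname{dist}(Z,\partial\Omega_j)\to0$, locally uniformly for $Z\in\partial O$. If not, then along a subsequence some fixed ball centered at a point $Z\in\partial O$ misses $\partial\Omega_j$. This ball contains a fixed point of $O$, where $u_j\ge c>0$, so it lies in $\Omega_j$. Harnack's inequality then gives $u_j(Z)\ge c'>0$. This contradicts $u_\infty(Z)=0$.

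Let $\Pi$ be the half-space obtained by moving $\partial O$ a distance $\varepsilon/2$ into $O$, and let $B=B(0,\varepsilon^{-2})$. For large $j$, the function $u_j$ is positive on $\overline\Pi\cap\overline B$, so this set misses $\partial\Omega_j$. By the claim, every point of $\partial\Pi\cap B$ is within $\varepsilon$ of $\partial\Omega_j$. Finally, $\operatorname{dist}(0,\partial\Pi)\le C_0+1$.

Thus $Q_j$ is $(\varepsilon,C_0+1)$-flat, a contradiction. ∎

## 8. Sharpness

**One coordinate cannot be replaced by two.** By [CFK], some elliptic matrix $A_2$ on the half-plane has singular elliptic measure. Let $A=\operatorname{diag}(I_{n-1},A_2(x_n,t))$ on $\mathbb R^{n+1}_+$. Planar solutions are solutions for $A$, so $\omega_A$ projects onto the planar elliptic measure and is itself singular.

**The exponent must depend on the ellipticity, even for scalar coefficients.** Let $\Omega=\{t>-|x_1|\}$ and $A=\gamma I$, where $\gamma=\Lambda$ for $t>0$ and $\gamma=1$ for $t<0$.

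In polar coordinates in the $(x_1,t)$-plane, $r^a\Theta(\vartheta)$ is a positive solution vanishing on $\partial\Omega$. Here $\Theta$ is the first Dirichlet eigenfunction of
$$-(\gamma\Theta')'=a^2\gamma\Theta\quad\text{on }(-\pi/4,\,5\pi/4).$$
The test function equal to $1$ on $(0,\pi)$ and linear on the two remaining intervals gives $a^2\le8/(\pi^2\Lambda)$.

By the boundary Harnack principle, the Poisson kernel is comparable to $r^{a-1}$ near the edge. Hence $(D)^A_p$ fails for $1<p\le\pi\sqrt{\Lambda/8}$. In particular, the $L^2$ theorem of Jerison and Kenig [JK] for symmetric matrices does not extend to this setting.

**What is not proved.** For nonsymmetric layered matrices, our converse uses both $A$ and $A^T$, as well as Harnack chains. We do not know whether these assumptions can be dropped. We claim no converse for the larger class in Theorem 1.6, and we do not treat the regularity problem. The Neumann analogue of Theorem 1.6 is false, since it already fails for DKP matrices in the half-space [Mo].
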